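\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathbb H}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\dtv}{\mathrm d_{\mathrm{TV}}}

\title{A sharp phase transition for the biased random walk on random interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
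\maketitle

\begin{abstract}
We study the random walk with bias $\beta>1$ on the interlacement set $\I^u\subset\Z^d$. For $d\ge4$ and every $u>0$ we prove a law of large numbers and identify a critical bias $\beta_c\in(1,\infty)$. The speed is positive below $\beta_c$, while above $\beta_c$ the displacement at time $n$ is $n^{\log\beta_c/\log\beta+o(1)}$. This proves, in a sharp form, a conjecture of Fribergh and Popov. For $d=4$ and large $u$ the transition is discontinuous: the speed is positive at $\beta_c$. For $d=3$ we find the exact sub-polynomial rate of escape. The law of large numbers rests on a decoupling, without sprinkling, between a half-space and the random set that the walk explores beyond it.
\end{abstract}

\section{Introduction and results}

Let $d\ge3$, $u>0$ and $\beta>1$, and let $\I=\I^u\subset\Z^d$ be the interlacement set of intensity $u$. We call $x_1=x\cdot e_1$ the \emph{level} of a site $x$, and think of $e_1$ as pointing upwards. Give each pair of neighbours $x,y\in\I$ the conductance
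\[
\cc(x,y)=\beta^{\max(x_1,y_1)} .
\]
The \emph{biased random walk} $(X_n)$ jumps from $x$ to $y$ with probability $\cc(x,y)/\cc(x)$, where $\cc(x)=\sum_y\cc(x,y)$. We write $\IP$ for the joint law of the interlacements, conditioned on $0\in\I$, and of the walk started at $0$.

For $K\subset\Z^d$, let $\overline K$ be the union of $K$ and its nearest neighbours. Let $\mathcal R_h$ be the union of the ranges of two independent simple random walks (SRW) on $\Z^d$, started at $0$ and stopped at level $h$. Put
\begin{equation}\label{Phi}
\Phi(h)=E\big[\exp\big(-u\capa(\overline{\mathcal R_h})\big)\big],\qquad
\zeta=-\lim_{h\to\infty}\frac{\log\Phi(h)}h,\qquad \beta_c=e^\zeta .
\end{equation}
Our main result is the following.

\begin{thm}\label{main}
Let $d\ge4$ and $u>0$. The limit $\zeta$ exists and belongs to $(0,\infty)$. For every $\beta>1$ there is a deterministic $v(\beta)\ge0$ such that, $\IP$-a.s.,
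\[
\lim_{n\to\infty}\frac{X_n}n=v(\beta)e_1
\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{\log(X_n\cdot e_1)}{\log n}=\min\Big(1,\frac{\log\beta_c}{\log\beta}\Big).
\]
Moreover, $v(\beta)>0$ if $\beta<\beta_c$, and $v(\beta)=0$ if $\beta>\beta_c$.
\end{thm}

\begin{thm}\label{jump}
Let $d=4$. There is $u_0<\infty$ such that $v(\beta_c)>0$ for every $u\ge u_0$. For these $u$ the speed is discontinuous at $\beta_c$.
\end{thm}

\begin{thm}\label{three}
Let $d=3$. For all $u>0$ and $\beta>1$, $\IP$-a.s.,
\[
\lim_{n\to\infty}\frac{\log\log n}{\log n}\,\log(X_n\cdot e_1)=\frac{\pi u}{3\log\beta}.
\]
\end{thm}

The model was introduced by Fribergh and Popov \cite{FP}. They proved that the walk is transient, that it is slower than any power of $n$ when $d=3$, and that its speed vanishes for large $\beta$ when $d\ge4$. They conjectured directional transience for $d\ge3$, and positive speed for $d\ge4$ and $\beta$ close to $1$. Theorems \ref{main} and \ref{three} contain both conjectures.

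On supercritical Bernoulli percolation clusters, the two phases were found in \cite{BGP03,Szn03}, and Fribergh and Hammond \cite{FH} proved that the transition is sharp. They conjectured that in their model the speed vanishes at the critical bias, as it does on Galton--Watson trees \cite{LPP} and on the percolation ladder \cite{LM}. Theorem \ref{jump} shows that interlacements can behave differently. The reason is that in $\Z^4$ two parts of a trap at distance $r$ attract each other with strength $r^{-2}$. Such interactions are known to produce discontinuities in one-dimensional systems \cite{AN}.

The proofs for Bernoulli percolation use regeneration times, and \cite{FP} identifies their absence as the obstacle for interlacements. Events concerning the walk are not monotone in the environment, so the usual inequalities with sprinkling do not apply to them. Sznitman's inequality without sprinkling \cite{Szn10} has error $k^{4-d}$ for two sets of capacity $k$ at distance $k$, which is not small when $d=4$. De Bernardini, Gallesco and Popov \cite{dBGP} improved it by comparing interlacements with a Poisson process of excursions, the \emph{noodle soup}, and proposed random walks on interlacements as an application. Their result concerns two translates of a deterministic finite set, whereas the set seen by the walk depends on the environment. We prove a decoupling suited to this situation.

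Let $T_n$ be the hitting time of level $n$, and let $Z_n=X_{T_n}$. For $x\in\I$, let $X^x$ be the sequence of increments of a new biased walk started at $x$ in the same environment. Put $X^x=\dagger$ if $x\notin\I$. Let $\mathbf L$ be the law of $X^0$ for unconditioned interlacements.

\begin{thm}\label{dec}
Let $d\ge4$, and let $\mathcal H_n$ be generated by $(X_t)_{t\le T_n}$ and $\I\cap\{x_1\le n\}$. Then
\[
\lim_{m\to\infty}\ \sup_{n\ge0}\ \IE\Big[\dtv\big(\IP[X^{Z_n+me_1}\in\cdot\mid\mathcal H_n],\,\mathbf L\big)\Big]=0 .
\]
\end{thm}

Several ideas come from earlier work. The comparison with a noodle soup is that of \cite{dBGP}, although we use an interpolation in place of soft local times. Lemma \ref{cond} is in the spirit of the conditional decoupling of \cite{AP}. Building a trap by inserting a loop is taken from \cite{FP}, and growing a cluster through independent layers from \cite{RS}. Spectral estimates for the walk outside its traps appear in \cite{Szn03,FH}. Rassoul-Agha \cite{RA} derived laws of large numbers by comparing an invariant measure with the original law on half-spaces. The constant $\pi u/3$ also governs local uniqueness of interlacements in $\Z^3$ \cite{Pre}. We do not decide whether $v(\beta_c)>0$ when $d\ge5$, or when $d=4$ and $u<u_0$.

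Section \ref{s:not} fixes the notation and Section \ref{s:tool} collects auxiliary results. Section \ref{s:traps} estimates the probability of a trap. Section \ref{s:env} transfers such estimates to the environment seen from the walk. Theorem \ref{dec} is proved in Section \ref{s:ns}, and the other theorems in Sections \ref{s:main} and \ref{s:last}.

\section{Notations and definitions}\label{s:not}

Constants $c,C$, and the meaning of ``large'', may depend on $d,u,\beta$. The exponents $a,A,A'$ and the constant $c_0$ introduced below depend \emph{only on $d$}. This matters for Theorem \ref{jump}.

We write $|x|$ for the maximum norm, $B(x,r)=\{y:|y-x|\le r\}$ and $B(r)=B(0,r)$. Paths are nearest-neighbour, and a path $\gamma$ with $n$ steps has \emph{weight} $p(\gamma)=(2d)^{-n}$. The law of SRW from $x$ is $P_x$, and that of the biased walk given $\I$ is $P^\I_x$. The Green function of SRW satisfies $g(x,y)\asymp(1+|x-y|)^{2-d}$. For finite $K$, let $e_K$ be its equilibrium measure, of total mass $\capa(K)$. SRW from $x$ hits $K$ with probability $\sum_yg(x,y)e_K(y)$. Also, $1/\capa(K)$ is the least energy $\sum_{x,y} g(x,y)\lambda(x)\lambda(y)$ of a probability measure $\lambda$ on $K$; see \cite{LL}.

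Under $\bP$, the interlacement process $\omega$ is a Poisson process of doubly infinite trajectories modulo time shift, with intensity $u\nu$, and $\I$ is the union of their ranges \cite{Szn10}. We write $\omega-x$ for the translated configuration. The set $W_K$ of trajectories that hit $K$ has $\nu$-mass $\capa(K)$. These trajectories enter $K$ according to $e_K$ and continue as SRW. Thus
\begin{equation}\label{both}
\nu(W_K\cap W_{K'})=\capa(K)+\capa(K')-\capa(K\cup K')\le C\,\frac{\capa(K)\capa(K')}{\operatorname{dist}(K,K')^{d-2}} .
\end{equation}
By reversibility, a trajectory rooted at a visit to $x$ consists of two independent SRWs:
\begin{equation}\label{root}
\int\sum_{t\in\Z}\ind\{w_t=x\}\,f\big((w_{t-i})_{i\ge0},(w_{t+i})_{i\ge0}\big)\,\nu(dw)=(E_x\otimes E_x)[f].
\end{equation}
In particular, a finite path $\gamma$ occurs in $\omega$ on average $up(\gamma)$ times.

Let $U$ be a box or a half-space. An \emph{excursion} in $U$ is a path of at least two steps whose endpoints are outside $U$ and whose other vertices are in $U$. Let $J(x,y)$ be the total weight of the excursions from $x$ to $y$. The \emph{bridge} law on these excursions is $P_{x,y}=p(\cdot)/J(x,y)$. Let $\G_U$ be generated by $\omega$ with the interiors of its excursions in $U$ erased. Then $\I\setminus U$ is $\G_U$-measurable. By the Markov property, given $\G_U$ the excursions are independent bridges.

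A random variable is \emph{$m$-local} if it is a function of the multiset of excursions of $\omega$ in $B(m)$. Functions of $\I\cap B(m)$ are $m$-local. The \emph{$K$-core} of a path is its part between its first and last visits to $K$.

We shall use Proposition 1 of \cite{RS}: for $r\ge1$, with $\bP$-probability at least $1-Ce^{-cr^{1/6}}$,
\begin{equation}\label{RS}
\I\cap B(r)\text{ is nonempty and lies in one component of }\I\cap B(2r).
\end{equation}

\section{Toolbox}\label{s:tool}

\begin{lem}\label{cap}
(i) A set meeting $h$ distinct hyperplanes orthogonal to a coordinate axis has capacity at least $ch$ if $d\ge4$, and at least $(1-o(1))\frac{\pi h}{3\log h}$ if $d=3$.

(ii) If $d=3$, a box with one side $h$ and the others $h^{o(1)}$ has capacity at most $(1+o(1))\frac{\pi h}{3\log h}$.

(iii) With probability at least $1-\delta$, the range of $n\ge2$ steps of SRW has capacity at least $c\delta n/\log n$ if $d\ge4$, and at least $c\delta\sqrt n$ if $d=3$.
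\end{lem}

\begin{proof}
Recall that $g(0,x)\sim3/(2\pi\|x\|_2)$ when $d=3$. For (i), choose one point in each hyperplane. The uniform measure on these points has energy at most $2h^{-1}\sum_{j=0}^h\max_{\|x\|_2\ge j}g(0,x)$.

For (ii), put unit charges on the axis of the box, prolonged by $h/\log h$ at both ends. Their potential is at least $(1-o(1))\frac3\pi\log h$ on the box. Its integral against the equilibrium measure is at most the total charge.

For (iii), the mean of $\sum_{i,j\le n}g(S_i,S_j)$ along a SRW $S$ is at most $Cn\log n$ if $d\ge4$, and at most $Cn^{3/2}$ if $d=3$. Apply Markov's inequality.
\end{proof}

\begin{lem}\label{loggain}
Let $d=4$. There is $c_0>0$ such that $\nu(W_K\cap W_{K'})\ge c_0\log h$ whenever $K,K'$ are finite connected sets, each containing $0$ and a point of norm $h$.
\end{lem}

\begin{proof}
For $1\le k\le h$ choose $y^k$ with $|y^k|=k$, in $K$ for even $k$ and in $K'$ for odd $k$. Let $N$ and $N'$ count the visits of a trajectory to the even and to the odd points. By \eqref{root}, $\int NN'd\nu=2I$, where
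\[
I=\sum_{k\text{ even},\ k'\text{ odd}}g(y^k,y^{k'})\ge c\log h .
\]
Expand $(NN')^2$ and put the four visits in chronological order. Some two consecutive visits have different parities, and $\sup_y\sum_kg(y,y^k)\le C$. Hence $\int(NN')^2d\nu\le CI$. These constants are absolute, and Cauchy--Schwarz gives $\nu(NN'>0)\ge cI$.
\end{proof}

\begin{lem}\label{bern}
Let $U$ be a box or a half-space, and let $f$ be a function of excursions in $U$ with values in $[0,\Gamma]$. Suppose that
\begin{equation}\label{Gam}
\sum_\gamma g(x,\gamma_0)p(\gamma)f(\gamma)\le\Gamma\quad\text{for all }x\notin U,
\end{equation}
where $\gamma_0$ is the first vertex of $\gamma$. Let $F$ be the sum of $f$ over the excursions of $\omega$. If $\bE F<\infty$, then for $t>0$
\[
\bP\big[|F-\bE F|>C\big(\sqrt{t\Gamma\bE F}+t\Gamma\big)\big]\le2e^{-t}.
\]
\end{lem}

\begin{proof}
The left side of \eqref{Gam} is the mean sum of $f$ over the excursions of SRW from $x$. Let $f_i$ be the values of $f$ on the successive excursions of a trajectory. Then $(\sum f_i)^j\le j!\sum_{i_1\le\dots\le i_j}f_{i_1}\cdots f_{i_j}$. Summing the last index first and using the Markov property gives
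\[
u\int\Big(\sum f_i\Big)^jd\nu\le j!\,(2\Gamma)^{j-1}\bE F .
\]
Campbell's formula yields $\log\bE e^{s(F-\bE F)}\le4\Gamma s^2\bE F$ for $|s|\le1/(4\Gamma)$, which implies the claim.
\end{proof}

\begin{lem}\label{bridge}
Let $U$ be a box and $K=\bigcup_jK_j$, where $K_j\subset B(y^j,r_j)$ and $B(y^j,3r_j)\subset U$. Suppose that $\kappa=\sum_j\capa(K_j)r_j^{2-d}$ is small enough. For an excursion $\gamma$ in $U$, let $q(\gamma)$ be the probability that the bridge with the same endpoints hits $K$. Let $Q$ be the sum of $q$ over the excursions of $\omega$. Then $q\le C\kappa$ and, with probability at least $1-2e^{-t}$,
\[
|Q-u\capa(K)|\le C\big(\kappa\capa(K)+\sqrt{t\kappa\capa(K)}+t\kappa\big).
\]
\end{lem}

\begin{proof}
A bridge is a Doob transform of SRW by a positive harmonic function in $U$. By Harnack's inequality, this function is constant up to a bounded factor on $B(y^j,2r_j)$. So from the boundary of that box the bridge hits $K_j$ with probability at most $C\capa(K_j)r_j^{2-d}$. Hence $q\le C\kappa$.

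SRW started outside $U$ hits $K$ with probability at most $C\kappa\le1/2$. The mean number of its excursions that hit $K$ is therefore at most $C\kappa$. This is \eqref{Gam} for $f=q$ and $\Gamma=C\kappa$. Since $\bE Q$ is the mean number of excursions of $\omega$ that hit $K$, it also gives $0\le\bE Q-u\capa(K)\le C\kappa\capa(K)$. Apply Lemma \ref{bern}.
\end{proof}

\begin{lem}\label{cond}
Let $m$ be large and $M\ge m^{10d}$. There is an $M$-local event $\mathcal D\in\G_{B(M)}$ with $\bP[\mathcal D^c]\le2e^{-\sqrt M}$ such that, for every $m$-local $f$ with values in $[0,1]$,
\[
\bE[f\mid\G_{B(M)}]\le C\,\bE f+e^{-M^{1/8}}\quad\text{on }\mathcal D .
\]
\end{lem}

\begin{proof}
Let $U=B(M)$, $K=B(m+1)$ and $\lambda=u\capa(K)$, so that $1\le\lambda\le M^{1/10}$. Take $\mathcal D=\{|Q-\lambda|\le M^{-1/8}\}$. Lemma \ref{bridge}, with one box of radius $M/3$ and $t=\sqrt M$, bounds $\bP[\mathcal D^c]$.

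The $K$-cores of the trajectories form a Poisson process of intensity $\lambda\bar\nu$. Here $\bar\nu(\sigma)=e_K(v)p(\sigma)e_K(w)/\capa(K)$ for a core $\sigma$ from $v$ to $w$. The variable $f$ is a function of the multiset of these cores. It is the same function of the multiset of $K$-cores of the excursions in $U$.

By \cite[Proposition 6.5.4]{LL}, SRW started at distance at least $cM$ and conditioned to hit $K$ enters at $v$ with probability $(1+O(m/M))e_K(v)/\capa(K)$. Start it on the boundary of $B(cM)$, with $c$ small. The paths that leave $U$ before hitting $K$ carry at most half of the hitting probability. Subtracting them gives the same estimate for the walk killed outside $U$. Apply this at both ends of a bridge, and note that $\bar\nu(\sigma\not\subset U)\le Cm/M$. A bridge with hitting probability $q$ therefore has core $\sigma$ with probability at most $(1+Cm/M)q\bar\nu(\sigma)$.

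Consequently, on $\mathcal D$, the conditional probability of a given multiset of $N$ cores exceeds its Poisson probability by a factor of at most
\[
(1+Cm/M)^N(Q/\lambda)^Ne^{\lambda-Q+N\max q}\le\exp\big(C(N+1)M^{-1/8}\big).
\]
This is bounded for $N\le N_0=\lceil M^{1/8}\rceil$. The conditional probability of more than $N_0$ cores is at most $Q^{N_0}/N_0!\le e^{-N_0}$.
\end{proof}

\section{Construction and cost of the traps}\label{s:traps}

\subsection{The exponent $\zeta$}\label{s:stack}

A \emph{crossing of height $h$} is a path from level $0$ to level $h$ whose other vertices lie strictly between these levels. The crossings from $0$ have total weight $1/(2dh)$, and those leaving $B(h^3)$ have weight at most $Ce^{-ch}$. So for large $h$ there is $y$ such that
\begin{equation}\label{cross}
\text{the crossings from $0$ to $y$ in $B(h^3)$ have total weight at least }h^{-3d}.
\end{equation}
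Define
\[
Y_h=\max_{x,x',y,y'}\ \sum_{\gamma:x\to y}\ \sum_{\gamma':x'\to y'}p(\gamma)p(\gamma')\,e^{-u\capa(\overline{\gamma\cup\gamma'})},
\]
where the sums are over crossings of height $h$ in $B(h^3)$.

Any $k$ pairs $(\gamma,\gamma')$ with the same four endpoints can be \emph{stacked}. Reflect every second pair in a horizontal hyperplane and reverse its orientation. Then translate the pairs vertically, so that each begins where the preceding one ends. The result is a pair of crossings of height $kh$, and it determines the $k$ original pairs.

\begin{prop}\label{zeta}
If $d\ge4$, then $\zeta$ exists, $0<\zeta<\infty$, and $h^{-1}\log Y_h\to-\zeta$. If $d=4$, then $\Phi(h)\le Ch^{48-c_0u}e^{-\zeta h}$.
\end{prop}

\begin{proof}
Straight paths and Lemma \ref{cap}(i) give $Y_h\ge e^{-Ch}$ and $\Phi(h)\le e^{-ch}$. By the same lemma, walks that leave $B(h^3)$ contribute at most $e^{-ch^3}$ to $\Phi(h)$. Cut the other walks at their last visits to level $0$. The initial parts with a given endpoint have total weight at most $g(0,0)$. Summing over the four endpoints of the remaining crossings gives
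\begin{equation}\label{PhiY}
\Phi(h)\le Ch^{12d}Y_h .
\end{equation}
Conversely, stack $k$ pairs and join $0$ to their two starting points by fixed paths in level $0$. Capacity is subadditive, so $\Phi(kh)\ge c(h)Y_h^k$. Since $\Phi$ is decreasing,
\[
\liminf_{n\to\infty}n^{-1}\log\Phi(n)\ge h^{-1}\log Y_h\quad\text{for every }h .
\]
Together with \eqref{PhiY}, this proves the first statement.

If $d=4$, then \eqref{both} and Lemma \ref{loggain} save $c_0\log h$ in capacity at each of the $k-1$ junctions of the stack. Letting $k\to\infty$ gives $Y_hh^{c_0u}\le e^{-\zeta h}$. Now use \eqref{PhiY} again.
\end{proof}

\subsection{Finite components in a half-space}

Put $\Lambda(h)=\zeta h$ if $d\ge4$, and $\Lambda(h)=\frac{\pi uh}{3\log h}$ if $d=3$. Let
\[
\Psi(h)=\bP\big[he_1\text{ belongs to a finite component of }\I\cap\{x_1\ge0\}\big].
\]

\begin{prop}\label{Psi}
We have $\Psi(h)\le e^{-(1-o(1))\Lambda(h)}$. If $d=4$, then $\Psi(h)\le Ch^{48-c_0u}e^{-\zeta h}$.
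\end{prop}

\begin{proof}
For finite $K$, let $\psi(K)$ be the probability that no infinite component of $\I\cap\{x_1\ge0\}$ meets $K$. By Mecke's formula and \eqref{root},
\begin{equation}\label{mecke}
\Psi(h)\le u\,E\big[\psi(\overline{\mathcal R})\big],
\end{equation}
where $\mathcal R$ is the union of the ranges of two independent SRWs from $he_1$, stopped at level $0$.

\emph{The case $d\ge4$.} Here $b$ and $j$ denote powers of $2$. Write $K_j=K\cap\{j\le x_1<2j\}$ and $K_{\ge j}=K\cap\{x_1\ge j\}$. We claim that, for every finite $K$,
\begin{equation}\label{claim}
\psi(K)\le C\sum_b\exp\big(-u\capa(K_{\ge b})-cb^{5/4}\big).
\end{equation}
By \eqref{mecke}, this gives $\Psi(h)\le C\sum_b\Phi(h-b-1)e^{-cb^{5/4}}$, where $\Phi=1$ at nonpositive arguments. The last factor decays faster than exponentially, so both assertions then follow from Proposition \ref{zeta}.

Say that a path from $y$ \emph{sows a $b$-seed} if the set it visits before leaving $B(y,b/2)$ has capacity at least $b^{3/2}$. This set is the seed. Apply Lemma \ref{cap}(iii) to $\lfloor b^{1/8}\rfloor$ consecutive blocks of $\lfloor b^{7/4}\rfloor$ steps. It shows that SRW sows a $b$-seed with probability at least $1-Ce^{-cb^{1/8}}$.

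Fix a large power of two $b_0$. Let $b_1\ge b_0$ be the smallest power of two such that $\capa(K_j)\le j^{5/4}$ for all $j\ge b_1/4$. Split $\omega$ into two independent parts: $\omega'$ consists of the trajectories that hit $K_{\ge b_1}$, and $\omega''$ of the others.

Let $\sS\subset\{b/2\le x_1\le3b\}$ be finite. Assume that either $b\ge b_1/8$ and $\capa(\sS)\ge b^{3/2}$, or $b=b_1/8$ and $\capa(\sS)\ge b^{5/4}$. Consider the trajectories that hit $\sS$, then reach level $2b$ before level $0$, and from there sow a $2b$-seed. Their $\nu$-mass is at least $\capa(\sS)/8$. By \eqref{both}, those that also hit $K_{\ge b_1}$ have mass at most
\[
\sum_{b_1\le j<8b}j^{5/4}+C\capa(\sS)\sum_{j\ge8b}j^{5/4-2}\le\capa(\sS)/16 .
\]
The new seed satisfies our assumption with $2b$ in place of $b$, so we can iterate. At step $i\ge0$ use an independent layer of $\omega''$ of intensity $u2^{-i-1}$. Some step fails with probability at most
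\begin{equation}\label{chain}
e^{-cb^{5/4}}+\sum_{i\ge1}\exp\big(-c2^{-i}(2^ib)^{3/2}\big)\le Ce^{-cb^{5/4}}.
\end{equation}
Otherwise $\omega''$ joins $\sS$ to infinity in $\{x_1\ge0\}$.

Give a trajectory of $\omega'$ rank $j$ if it hits $K_j$ but not $K_{\ge2j}$. Call it \emph{fertile} if it sows a $j$-seed from its first visit to $K_j$. The infertile trajectories have total mass at most $\sum_jCj^{5/4}e^{-cj^{1/8}}\le C$. So, for $b\ge b_1$, the probability of no fertile trajectory of rank at least $b$ is at most $Ce^{-u\capa(K_{\ge b})}$.

If the highest rank of a fertile trajectory is $b$, apply \eqref{chain} to its seed. This case contributes at most $C\exp(-u\capa(K_{\ge2b})-cb^{5/4})$ to $\psi(K)$. If there is no fertile trajectory and $b_1>b_0$, minimality of $b_1$ lets us apply \eqref{chain} to $\sS=K_{b_1/8}$. The contribution is at most $C\exp(-u\capa(K_{\ge b_1})-cb_1^{5/4})$. The same bound holds when $b_1=b_0$, after increasing $C$. This proves \eqref{claim}.

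\emph{The case $d=3$.} Fix $\delta\in(0,1/2)$. We now require a $b$-seed to have capacity at least $\eta b$. By Lemma \ref{cap}(iii), we can choose $\eta=\eta(\delta)$ so that, for large $b$, SRW sows one with probability at least $1-\delta$. Take $b=\lceil\delta h\rceil$. In a first layer of intensity $(1-\delta)u$, some trajectory sows a $b$-seed on entering $K_{\ge b}$, except with probability $\exp(-(1-\delta)^2u\capa(K_{\ge b}))$.

Continue from this seed as above, with independent layers of intensities $\delta u2^{-i/2}/4$. There is now no set to avoid. The failure probability is at most $\sum_i\exp(-c_\delta2^{i/2}b)\le C_\delta e^{-c_\delta h}$. For $K=\overline{\mathcal R}$, Lemma \ref{cap}(i) gives $u\capa(K_{\ge b})\ge(1-\delta-o(1))\Lambda(h)$. Insert this in \eqref{mecke} and let $\delta\to0$.
\end{proof}

We must also exclude components that are wide but shallow.

\begin{lem}\label{flat}
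Let $s=\lfloor r^{1/(20d)}\rfloor$, and let $K$ be the component of $0$ in $\I\cap B(2r)\cap\{x_1\ge0\}$. Then
\[
\bP\big[K\not\subset B(r),\ K\subset\{x_1<s\}\big]\le Ce^{-\sqrt r}.
\]
\end{lem}

\begin{proof}
On this event, some level $i\in[0,s)$ contains at least $r/s$ points of $K\cap B(r)$. Fix $i$. For $y\in B(r)$ of level $i$, a \emph{spike} at $y$ is an excursion in $\{x_1>i\}$ from $y$ to $y$ that stays in $B(y,s^3)$ and reaches level $i+s$. By \eqref{cross}, the spikes at $y$ have total weight $\rho\ge s^{-6d}$.

Erase all spikes from $\omega$. Weights are multiplicative under concatenation. So, given the erased configuration, its visits to such points $y$ carry independent geometric numbers of spikes, each equal to zero with probability $1-\rho$. On our event no spike meets $K$, since it would then be contained in $K$. Thus $K$ is also the component of $0$ in the erased configuration, and at least $r/s$ visits determined by that configuration carry no spike. The probability is at most $s(1-\rho)^{r/s}\le Ce^{-\sqrt r}$.
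\end{proof}

\section{The environment seen from the walk}\label{s:env}

\subsection{Upper bounds}

\begin{lem}\label{exit}
There is $a\in(0,1)$ such that, for $L\ge1$ and $R\ge L^2$,
\[
\IP[X\text{ leaves }B(R)\text{ by time }T_L]\le Ce^{-R^a}.
\]
In particular, all $T_n$ are a.s.\ finite.
\end{lem}

\begin{proof}
Let $R$ be large, $r=\lfloor R^{1/(4d+4)}\rfloor$, and $s$ as in Lemma \ref{flat}. Outside an event of probability $Ce^{-R^a}$, the following holds around every point of $B(3R)$: the event of Lemma \ref{flat} fails, and \eqref{RS} holds at scales $\lfloor s/4\rfloor$ and $2\lfloor s/4\rfloor$. Fix such an environment and put $D=\I\cap B(R)\cap\{x_1<L\}$.

Call $x\in\I$ \emph{free} if its component in $\I\cap\{y:y_1\ge x_1\}$ is not contained in $B(x,r)$. A finite connected set of non-free vertices has diameter at most $2r$, as one sees from its lowest vertex.

A free $x\in D$ is joined, within $B(x,2r)$ and without going below $x$, to a vertex $y$ of level $x_1+s$. By \eqref{RS} we can continue to level $L$ within distance $s$ of the vertical half-line above $y$. So there is a self-avoiding path $\gamma_x$ in $\I$ from $x$ to level $L$ which never goes below $x$ and stays within horizontal distance $3r$ of it. For such $x$, and for every edge $e$,
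\[
\sum_{e'\in\gamma_x}\cc(e')^{-1/2}\le Cr^{d-1}\beta^{-x_1/2},\qquad
\sum_{z:\,e\in\gamma_z}\beta^{z_1/2}\le Cr^{d-1}\cc(e)^{1/2}.
\]
For $f$ supported in $D$, Cauchy--Schwarz along $\gamma_x$ gives
\[
\cc(x)f(x)^2\le Cr^{d-1}\beta^{x_1/2}\sum_{e\in\gamma_x}\cc(e)^{1/2}(\nabla_ef)^2 .
\]
Summing over $x$, we obtain
\begin{equation}\label{hardy}
\sum_{x\text{ free}}\cc(x)f(x)^2\le Cr^{2d-2}\sum_e\cc(e)(\nabla_ef)^2 .
\end{equation}

Observe the walk only at free vertices, and kill it when it leaves $D$. This chain is reversible for $\cc(\cdot)$. Its Dirichlet form at a function is the least energy of an extension supported in $D$. By \eqref{hardy} and the Perron--Frobenius theorem, its kernel has norm at most $1-cr^{2-2d}$.

The first free vertex visited lies in $B(2r+1)$. The chain therefore survives $t=r^{2d}L$ steps with probability at most
\[
CR^d\beta^{L+3r}e^{-cr^2L}\le Ce^{-r}.
\]
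Otherwise, until it leaves $D$, the walk stays within distance $(t+2)(2r+2)<R$ of the origin. It then leaves $D$ at level $L$.
\end{proof}

The next proposition transfers local estimates to the position of the walk, with a polynomial loss and uniformly in time.

\begin{prop}\label{transfer}
There is $A$ such that, for all large $m$, all $n\ge0$ and all $m$-local $f$ with values in $[0,1]$,
\[
\IE f(\omega-Z_n)\le m^A\,\bE f+e^{-m}.
\]
\end{prop}

\begin{proof}
Fix an integer $\ell\ge\max(10d,3/a)$. Put $A=2d\ell+1$, $M=m^\ell$ and $R=4M^2$. We use induction on $n$, simultaneously for all large $m$. If $n\le2M$, Lemma \ref{exit} and a union bound over $Z_n\in B(R)$ give $CR^d\bE f+Ce^{-R^a}$, which suffices.

Let $n'=n-2M>0$. Write $\mathcal D_y=\{\omega-y\in\mathcal D\}$, with $\mathcal D$ from Lemma \ref{cond}, and set
\[
f'=1\wedge\Big(\ind_{\{0\in\I\}}P_0^\I[X\text{ leaves }B(R)\text{ by time }T_{2M}]+\sum_{y\in B(R)}\ind_{\mathcal D_y^c}\Big).
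\]
This variable is $2R$-local, and $\bE f'\le e^{-m^2}$. By the Markov property at $T_{n'}$,
\[
\IE f(\omega-Z_n)\le\IE f'(\omega-Z_{n'})+\sum_z\ \sum_{y\in B(z,R),\,y_1=n}\IE\big[f(\omega-y);\,Z_{n'}=z,\,\mathcal D_y\big].
\]
The box $B(y,M)$ lies above level $n'$. Hence $\ind_{\{0\in\I\}}P^\I_0[Z_{n'}=z]$ is $\G_{B(y,M)}$-measurable, and Lemma \ref{cond} applies to the sum. Using the induction hypothesis for the first term, we obtain the bound
\[
(2R)^Ae^{-m^2}+e^{-2R}+CR^d\big(\bE f+e^{-M^{1/8}}\big)\le m^A\bE f+e^{-m}.\qedhere
\]
\end{proof}

Put $\tau_n=T_{n+1}-T_n$ and $\Delta_n=\max_{T_n\le t\le T_{n+1}}|X_t-Z_n|$.

\begin{cor}\label{tails}
There is $A'$ such that, for all $n\ge0$ and all large $R$ and $h$,
\begin{align}
\IP[\Delta_n>R]&\le CR^Ae^{-R^a},\label{Delta}\\
\IP[\tau_n>h^{A'}\beta^h]&\le h^{A'}\Psi(h)+e^{-h^2}.\label{tau}
\end{align}
\end{cor}

\begin{proof}
For \eqref{Delta}, apply Proposition \ref{transfer} to the quenched probability of the event in Lemma \ref{exit}, with $L=1$.

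For \eqref{tau}, let $R=\lceil h^{3/a}\rceil$ and $D=\I\cap B(R)\cap\{x_1\le0\}$. Except with $\bP$-probability $CR^d\Psi(h)$, each $x\in D$ is joined to $\I\setminus D$ by a path of at most $|D|$ edges that does not go below level $x_1-h$. The mean number of visits to $x$ before leaving $D$ is then at most $\cc(x)R_{\rm eff}(x,\I\setminus D)\le C|D|\beta^h$.

So the mean exit time from any point of $D$ is at most $CR^{2d}\beta^h$. By the Markov property, the exit time exceeds $C'h^3R^{2d}\beta^h$ with probability at most $e^{-h^3}$. Let $f$ be the quenched probability, from $0$, that the exit is later than this or is not at level $1$; put $f=0$ if $0\notin\I$. Then $f$ is $(R+1)$-local and $\bE f\le CR^d\Psi(h)+Ce^{-h^3}$. Apply Proposition \ref{transfer}.
\end{proof}

\subsection{The walk finds the traps}

Put $h_n=\zeta^{-1}\log n$ if $d\ge4$, and $h_n=\frac3{\pi u}\log n\log\log n$ if $d=3$. In both cases $\Lambda(h_n)\sim\log n$.

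\begin{prop}\label{lower}
$\IP$-a.s., $\liminf_{n\to\infty}h_n^{-1}\log T_n\ge\log\beta$.
\end{prop}

\begin{proof}
Fix a small $\eps>0$. Let $h=\lfloor(1-\eps)h_n\rfloor$ and $b=\lceil h/\log^2h\rceil$, so that $b=o(\Lambda(h))$.

\emph{A family of loops.} If $d\ge4$, fix $s$ with $Y_s\ge e^{-(1+\eps/5)\zeta s}$, and fix endpoints attaining $Y_s$. If $d=3$, let $s=\lceil\log^3h\rceil$ and use the endpoints of \eqref{cross} for both crossings. Stack $2\lfloor(h-b)/(2s)\rfloor$ pairs of crossings of height $s$, as in Section \ref{s:stack}, and translate the stack by $be_1$.

Form a loop $\gamma$ as follows. It goes straight from $0$ to $be_1$, up the first crossing, down the second, back to $be_1$, and straight down to $0$. The connections at the bottom and top of the stack are fixed shortest horizontal paths. Let $K_\gamma$ be the set of vertices of $\gamma$ of level at least $b$. It lies within distance $s^3$ of the vertical axis, and its top level belongs to $[h-2s,h]$.

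Use subadditivity of capacity if $d\ge4$, and \eqref{cross} with Lemma \ref{cap}(ii) if $d=3$. For large $h$ we get
\begin{equation}\label{loops}
\capa(\overline{K_\gamma})\le C_\eps\Lambda(h),\qquad
\sum_\gamma p(\gamma)e^{-u\capa(\overline{K_\gamma})}\ge e^{-(1+\eps/4)\Lambda(h)}.
\end{equation}

\emph{Room for a loop.} Let $U=B((h+1)e_1,h)$, which lies above level $0$. Cover $\overline{K_\gamma}$ by $O(\log\log h)$ boxes $B(je_1,j/4)$ with $b\le j\le h$. For this cover, $\kappa\to0$ in Lemma \ref{bridge}, uniformly in $\gamma$. Indeed, each box contributes at most $C_\eps/b$ if $d\ge4$, and at most $C/\log h$ if $d=3$. So for each $\gamma$, with probability at least $1-2e^{-\sqrt h}$,
\[
\bP[\I\cap\overline{K_\gamma}=\emptyset\mid\G_U]=\prod(1-q)\ge\exp\big(-u\capa(\overline{K_\gamma})-o(\Lambda(h))\big).
\]
Define the $3h$-local variable $G=\sum_\gamma p(\gamma)\bP[\I\cap\overline{K_\gamma}=\emptyset\mid\G_U]$. Apply Markov's inequality to the part of the sum in \eqref{loops} for which the last bound fails. This gives
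\begin{equation}\label{G}
\bP\big[G<e^{-(1+\eps/2)\Lambda(h)}\big]\le4e^{-\sqrt h}.
\end{equation}

\emph{Inserting the loop.} Fix a level $j\ge0$ and let $\mathcal F_j=\sigma(X_t:t\le T_j)$. Let $E_\gamma$ be the event that $\gamma$ occurs in $\omega-Z_j$ and that this occurrence accounts for all visits to $\overline{K_\gamma}$. These events are disjoint, since all our loops are excursions above level $0$ that pass through $be_1$.

The quenched probability of a given path $(X_t)_{t\le T_j}$ depends only on $\I\cap\{x_1\le j\}$. It vanishes unless the last vertex of the path is in $\I$. Inserting the loop at a visit of $\omega$ to that vertex does not change it. By \eqref{root} and Mecke's formula, such an insertion has weight $p(\gamma)$. Therefore
\[
\IP[E_\gamma\mid\mathcal F_j]\ge p(\gamma)\,\IP[\I\cap(Z_j+\overline{K_\gamma})=\emptyset\mid\mathcal F_j].
\]
Summing gives $\IP[\bigcup_\gamma E_\gamma\mid\mathcal F_j]\ge\IE[G(\omega-Z_j)\mid\mathcal F_j]$.

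On $E_\gamma$, take $Z_j$ as the origin. The set $K_\gamma$ is attached to the rest of $\I$ only by the edge below $be_1$. The walk goes straight to $be_1$ with probability at least $e^{-Cb}$. By the series bound on resistance, it then reaches a fixed top vertex $y$ of $K_\gamma$ before returning to $be_1$ with probability at least $c/|K_\gamma|$. By reversibility, $P_y^\I[X_t=be_1]\le C\beta^{b+2s-h}$ for every $t$. It follows that
\begin{equation}\label{try}
\IP\big[T_{j+2h}-T_j\ge\beta^{(1-\eps)h}\mid\mathcal F_j\big]\ge e^{-o(\Lambda(h))}\,\IE[G(\omega-Z_j)\mid\mathcal F_j].
\end{equation}

\emph{Repeated attempts.} Call $j$ \emph{favourable} if the left side of \eqref{try} is at least $e^{-(1+\eps)\Lambda(h)}=n^{-1+\eps^2+o(1)}$. This is an $\mathcal F_j$-measurable event. By \eqref{G} and Proposition \ref{transfer}, it fails with probability at most $Ch^Ae^{-\sqrt h}$.

Consider the $\lfloor n/(2h)\rfloor$ attempts $j=0,2h,4h,\dots$. By Markov's inequality, at least half are favourable, except with probability $Ch^Ae^{-\sqrt h}$. Successive conditioning gives
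\[
\IP[T_n<\beta^{(1-\eps)h}]\le Ch^Ae^{-\sqrt h}+\exp\big(-n^{\eps^2+o(1)}\big).
\]
This is summable along $n=2^i$. Since $T_n$ increases and $h_{2n}\sim h_n$, we conclude by letting $\eps\to0$.
\end{proof}

\section{Comparison with the noodle soup}\label{s:ns}

In this section $d\ge4$, $m$ is large, and $\eps>0$ is a small number depending only on $d$. Excursions are taken in $\HH=\{x_1\ge1\}$, whose boundary is $\Pi=\{x_1=0\}$. The \emph{noodle soup} is the Poisson process of these excursions with intensity $\mu=up$.

\subsection{Poisson approximation for an exploration}

Let $\mathcal C=\{x:x_1\ge m/2,\ |x|\le x_1^{1+\eps}\}$. A set is \emph{thin} if it is contained in $\mathcal C$ and has at most $j^\eps$ points on each level $j$.

The biased walk from $me_1$ can be generated by querying the environment, first at $me_1$ and then at the neighbours of its successive positions. We kill it just before a query that would make the queried set cease to be thin. This \emph{killed walk} makes sense with any subset of $\Z^d$ as environment, if we let it stay put at an isolated site.

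By \eqref{Delta}, with probability tending to one as $m\to\infty$, we have $\Delta_i\le(m+i)^{\eps/(2d)}$ for all $i$. For the walk from $me_1$, these bounds make the queried set thin. Hence
\begin{equation}\label{kill}
\text{under $\bP$, the probability of being killed tends to $0$ as $m\to\infty$.}
\end{equation}

The killed walk sees only the $\mathcal C$-cores of the excursions. Let $\Sigma$ be the countable set of these cores, and $\Sigma_\sA$ the set of those that meet $\sA$. For a measure $\lambda$ on $\Sigma$, put
\[
\|\lambda\|=\sup_{\sA\text{ thin}}\lambda(\Sigma_\sA).
\]
Let $\eta,\eta'$ be random collections of cores. Add the same deterministic set of sites to the range of each, and consider the total variation distance between the laws of the two killed walks. We write $\mathsf d(\eta,\eta')$ for its supremum over the added set. This distance is subadditive under independent superposition. That includes countable superpositions in which each site meets finitely many cores, since it suffices to test events involving finitely many steps.

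\begin{lem}\label{poisson}
(a) If $\eta$ has mean measure $\lambda$, then $\mathsf d(\eta,\emptyset)\le\|\lambda\|$.

(b) For finite measures $\lambda$ and $\varphi\lambda$, we have $\mathsf d(\Poi(\varphi\lambda),\Poi(\lambda))\le\|(\varphi-1)^2\lambda\|^{1/2}$.

(c) Let $\eta$ consist of independent samples from finitely many sub-probability measures $P_i$ on $\Sigma$, where the missing mass means that no core is present. Let $\lambda=\sum_iP_i$. If $P_i\le\delta\lambda$ for all $i$, then
\[
\mathsf d(\eta,\Poi(\lambda))\le8\sqrt\delta\,\sum_i\|P_i\|^{3/2}.
\]
\end{lem}

\begin{proof}
Fix the added set, a finite number of steps, and the uniform variables that drive the walk. The queried set $\sA(\eta)$, and the indicator $F(\eta)$ of an event for the walk, are now functions of $\eta$. Adding cores that miss $\sA(\eta)$ changes neither. This proves (a).

For (b), let each query reveal all the cores through the queried site. Given the earlier queries, the newly revealed cores form a Poisson process on a known subset of $\Sigma$. The likelihood ratio of the whole record is thus
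\begin{equation}\label{LR}
\exp\Big(-\int_{\Sigma_\sA}(\varphi-1)\,d\lambda\Big)\prod_{\sigma\text{ revealed}}\varphi(\sigma).
\end{equation}
The relative entropy is the mean, under $\Poi(\varphi\lambda)$, of $\int_{\Sigma_\sA}(\varphi\log\varphi-\varphi+1)d\lambda$. It is at most $\|(\varphi-1)^2\lambda\|$, and Pinsker's inequality gives (b).

For (c), construct $\eta_t$ by keeping each original sample with probability $1-t$ and adding an independent $\Poi(t\lambda)$. Let $\eta_t^i$ be $\eta_t$ without the $i$-th original sample. Write $D_\sigma F(\eta)=F(\eta+\sigma)-F(\eta)$. Then
\[
\frac d{dt}EF(\eta_t)=\sum_i\int E\big[D_\sigma F(\eta_t)-D_\sigma F(\eta_t^i)\big]P_i(d\sigma)=(1-t)\sum_iI_i,
\]
where $I_i=\iint E[D_\sigma D_{\sigma'}F(\eta_t^i)]\,P_i(d\sigma)P_i(d\sigma')$. We bound $I_i$ in two ways.

If $D_\sigma D_{\sigma'}F(\eta)\ne0$, then one of the two cores, say $\sigma$, meets $\sA(\eta)$, and the other meets $\sA(\eta)\cup\sA(\eta+\sigma)$. So $|I_i|\le8\|P_i\|^2$.

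Also, $I_i$ is the second derivative at $s=0$ of $EF(\eta_t^i)$ when the Poisson intensity is changed to $t\lambda+sP_i$. Put $\theta=dP_i/d(t\lambda)\le\delta/t$. Condition on the original samples and differentiate \eqref{LR} with $\varphi=1+s\theta$. We get
\[
I_i=E\Big[F\cdot\Big(N^2-\sum\theta(\sigma)^2\Big)\Big],\qquad N=\sum\theta(\sigma)-P_i(\Sigma_\sA),
\]
with sums over the revealed Poisson cores. The variable $N$ is a martingale in the number of queries. Hence $N^2$ and $\sum\theta^2$ both have mean $E\int_{\Sigma_\sA}\theta\,dP_i$, and $|I_i|\le2\delta\|P_i\|/t$. Take the geometric mean of the two bounds and integrate over $t\in(0,1)$.
\end{proof}

\subsection{Estimates for the bridges}

Let $H(v,x)$ be the probability that SRW from $v\in\HH$ first hits $\Pi$ at $x$. By \cite[Theorem 8.1.2]{LL},
\begin{equation}\label{kernel}
H(v,x)\asymp v_1|v-x|^{-d},\qquad J(x,y)\asymp(1+|x-y|)^{-d}.
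\end{equation}
We also use the gambler's ruin estimate
\begin{equation}\label{ruin}
P_v[\text{SRW leaves $B(v,r)$ by the time it hits }\Pi]\le Cv_1/r .
\end{equation}

Scales $k,k'$ range over $m,2m,4m,\dots$. Put $\Pi_m=\Pi\cap B(m)$, and $\Pi_k=\Pi\cap B(k)\setminus B(k/2)$ for $k>m$. The \emph{class} $(k,k')$ consists of the excursions from $\Pi_k$ to $\Pi_{k'}$. We discuss $k\le k'$; the other classes are treated by time reversal. A class is \emph{near} if $k'\le k^{d-3/2}$, and \emph{far} otherwise. For an excursion of the class with endpoints $x,y$, set
\[
\vartheta=\Big(\frac{1+|x-y|}{k'}\Big)^d\le C,\qquad N=\frac{k^{d-1}}{k'}.
\]
For a near class, $k^{1/2}\le N\le k^{d-2}$. By \eqref{kernel}, the $\mu$-integral of $\vartheta$ over a class is at most $CN$.

We regard $P_{x,y}$ as a sub-probability measure on cores. Let $\mu_{k,k'}$ be the measure on cores induced by $\mu$ restricted to the class. The symbol $\lesssim$ denotes an inequality up to a factor $Ck^{C_1\eps}$, where $C_1$ depends only on $d$.

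\begin{lem}\label{geom}
Let $x\in\Pi_k$ and $y\in\Pi_{k'}$. Then $\|P_{x,y}\|\lesssim k^{3-d}\vartheta$. For a near class, the density $dP_{x,y}/d\mu_{k,k'}$ at a core depends only on its endpoints $v,w$. Calling it $\chi_{v,w}(x,y)$, we have
\[
\chi_{v,w}(x,y)\lesssim\frac1N,\qquad \sum_{y\in\Pi_{k'}}J(x,y)\chi_{v,w}(x,y)\lesssim k^{1-d}.
\]
\end{lem}

\begin{proof}
A point $v\in\mathcal C$ of level $j$ is at distance at least $c(j\vee k^{1-\eps})$ from both $x$ and $y$. The larger of the two distances is at least $ck'k^{-\eps}$. So the bridge visits $v$ with probability at most
\[
\frac{H(v,x)H(v,y)}{J(x,y)}\lesssim\vartheta\,j^2(j\vee k^{1-\eps})^{-d}.
\]
Multiply by $j^\eps$ and sum over $j$. Since $d\ge4$, this gives the first bound.

Let $\widetilde H(v,x)$ be the total weight of the paths from $v$ to $x$ whose intermediate vertices lie in $\HH\setminus\mathcal C$. Decomposing an excursion at the ends of its core gives
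\[
\chi_{v,w}(x,y)=\frac1{uJ(x,y)}\,\frac{\widetilde H(v,x)}{\widetilde H(v,\Pi_k)}\,\frac{\widetilde H(w,y)}{\widetilde H(w,\Pi_{k'})}.
\]
It remains to show that $\widetilde H(v,x)\lesssim k^{1-d}\widetilde H(v,\Pi_k)$; the argument for $k'$ is the same.

Let $L$ be a large constant. Choose an integer $\rho\asymp k^{1-\eps}$ such that $B(x,L\rho)$ misses $\mathcal C$. For $z\in\HH$ with $|z-x|=2\rho$, \eqref{kernel} and \eqref{ruin} give
\[
\widetilde H(z,x)\le Cz_1\rho^{-d},\qquad
\widetilde H\big(z,\Pi_k\cap B(x,\rho)\big)\ge\frac{cz_1}\rho-\frac{Cz_1}{L\rho}\ge\frac{c'z_1}\rho .
\]
The claim follows from the Markov property at the first visit to $B(x,2\rho)$.
\end{proof}

\subsection{Proof of Theorem \ref{dec}}

Put $R=k^{2d^2}$. Say that $\omega$ is \emph{$k$-regular} if it and its time reversal have the following properties.
\begin{itemize}
\item[(R1)] Among the excursions starting in $\Pi_k$, at most $k^{3/5}$ leave $B(k^{d-3/2}/2)$, and at most $k^{1/5}$ leave $B(R)$.
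\item[(R2)] For every near class $(k,k')$, and all possible endpoints $v,w\in B(R)$ of its cores,
\[
\sum\vartheta\le CN,\qquad\Big|\sum\chi_{v,w}-1\Big|\lesssim N^{-1/2}.
\]
The sums are over the excursions of $\omega$ in this class that stay in $B(R)$.
\end{itemize}
This event is $R$-local. To bound its probability, apply Lemma \ref{bern} with $t=k^\eps$, using $\sup_z\sum_{x\in\Pi_k}g(z,x)\le Ck$. For the two counts and for $\vartheta$, \eqref{kernel} and \eqref{ruin} allow $\Gamma=C$. The respective means are at most $Ck^{1/2}$, $C$ and $CN$. For $\chi_{v,w}$, Lemma \ref{geom} allows $\Gamma\lesssim1/N$. Its sum over the whole class has mean exactly $1$, and the restriction to $B(R)$ lowers the mean by $\lesssim1/N$. With suitable constants in (R2), we obtain
\[
\bP[\omega\text{ is not $k$-regular}]\le CR^{3d}e^{-k^\eps}.
\]
Call $\omega$ \emph{regular} if it is $k$-regular at all scales $k\ge m$. By Proposition \ref{transfer}, as $m\to\infty$,
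\begin{equation}\label{reg}
\bP[\omega\text{ is regular}]\to1,\qquad\inf_n\IP[\omega-Z_n\text{ is regular}]\to1 .
\end{equation}

Fix the endpoints of the excursions of a regular configuration. We compare independent bridges having these endpoints with the noodle soup, class by class.

The far classes starting in $\Pi_k$ contain at most $k^{3/5}$ bridges in all, by (R1). Their $\mu$-mass is at most $Ck^{1/2}$. By Lemmas \ref{geom} and \ref{poisson}(a), removing them from both processes costs $\lesssim k^{3/5+3-d}\le k^{-2/5}$ in the distance $\mathsf d$.

Now take a near class. Since $k^{1/5}\le N^{1/2}$, (R1) shows that the bounds in (R2) also hold for the sums over all its excursions. These sums depend only on the endpoints. Delete from both processes the cores that leave $B(R)$. By \eqref{ruin}, a bridge leaves $B(R)$ with probability at most $C/(RJ(x,y))\le C\vartheta k'^d/R$. So each process changes with probability at most $C/k$.

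Let $P_i$ be the laws of the remaining cores, and restrict $\mu_{k,k'}$ in the same way. Then
\[
\lambda=\sum_iP_i=\varphi\,\mu_{k,k'},\qquad|\varphi-1|\lesssim N^{-1/2}.
\]
In particular $\varphi\ge1/2$, so $P_i\le\delta\lambda$ with $\delta\lesssim1/N$. Also, $\|\mu_{k,k'}\|\lesssim k^{3-d}N$ by Lemma \ref{geom}. Parts (c) and (b) of Lemma \ref{poisson} bound the cost of this class by
\[
\lesssim N^{-1/2}\,N\,k^{3(3-d)/2}+k^{(3-d)/2}\le2k^{-1/2}.
\]

There are $O(\log k)$ near classes for each $k$. For small $\eps$, the total cost over all scales is therefore at most $Cm^{-1/4}$. Thus, for regular $\omega$, the law of the killed walk given $\G_\HH$ is within $Cm^{-1/4}$ of its law in the noodle soup.

Average under $\bP$ and use \eqref{kill} and \eqref{reg}. This shows that the law in the noodle soup is within $o(1)$ of $\mathbf L$. For regular $\omega$, the conditional law of the killed walk is then within $o(1)$ of $\mathbf L$. In particular its killing probability is $o(1)$, so the same holds for the walk without killing.

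Finally, the walk up to $T_n$ uses only $\I\cap\{x_1\le n\}$. Given this walk and $\G_{\{x_1>n\}}$, the excursions above level $n$ are therefore still independent bridges. Apply the preceding conclusion to $\omega-Z_n$, and use \eqref{reg}. Conditioning on the smaller $\sigma$-field $\mathcal H_n$ can only decrease the mean distance. \qed

\section{Proof of Theorem \ref{main}}\label{s:main}

The assertion about $\zeta$ is Proposition \ref{zeta}. By \eqref{Delta}, in every dimension $d\ge3$,
\begin{equation}\label{small}
\Delta_n\le(\log n)^{2/a}\quad\text{for all large }n,\ \IP\text{-a.s.}
\end{equation}

\emph{The law of large numbers.} Put $\xi_n=(\tau_n,Z_{n+1}-Z_n)$ for $n\ge0$, and $\xi_n=(1,e_1)$ for $n<0$. By Corollary \ref{tails} and Proposition \ref{Psi}, the laws of $(\I-Z_n,(\xi_{n+j})_{j\in\Z})$ are tight in the product topology. Let $\IQ$ be a limit point of their Ces\`aro averages, and denote the canonical variables by $(\mathcal J,(\xi_j))$.

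Under $\IQ$ the sequence $(\xi_j)$ is stationary, and its spatial component is integrable by \eqref{Delta}. The set $\mathcal J$ contains $0$. It is connected, by \eqref{RS} and Proposition \ref{transfer}. Given $\mathcal J$ and $(\xi_j)_{j<0}$, the sequence $(\xi_j)_{j\ge0}$ is distributed as for the biased walk on $\mathcal J$ from $0$. This property passes to the limit because the quenched probability of given values of $\xi_0,\dots,\xi_k$ depends on finitely many sites.

By the ergodic theorem, the forward and backward averages of $(\xi_j)$ converge $\IQ$-a.s.\ to the same limit $V\in[1,\infty]\times\mathbb R^d$. In particular, $V$ is a function of $(\xi_j)_{j<0}$. For a path, let $\mathcal V=\lim_k(T_k/k,Z_k/k)$ if the limit exists, and give $\mathcal V$ a separate value otherwise. This quantity is unchanged by translating the path or removing an initial segment. The walk from $0$ satisfies $\mathcal V=V$ a.s., and it can reach any $x\in\mathcal J$ with positive probability. So the walk from any $x\in\mathcal J$ also satisfies $\mathcal V=V$ a.s.

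Let $\eps_m$ be the supremum in Theorem \ref{dec}. Let $E$ be a cylinder event for $(\xi_j)_{j<0}$, and $E'$ a cylinder event for the increments of a walk. Passing to the limit gives
\[
\big|\IQ[E,\ X^{me_1}\in E']-\IQ[E]\,\mathbf L[E']\big|\le\eps_m .
\]
By approximation this holds for all measurable $E,E'$. For a Borel set $S$, take $E=\{V\in S\}$, and let $E'$ be the event that the walk is not $\dagger$ and $\mathcal V\notin S$. The joint probability is zero. Letting $m\to\infty$, we find
\[
\IQ[V\in S]\;\IP[\mathcal V\notin S]=0 .
\]
Let $S$ run through shrinking neighbourhoods of any point in the support of $V$. Then $\mathcal V$ equals that point $\IP$-a.s. Hence the support is a single point. Its first component is $\IE_\IQ\tau_0$, and its second is $e_1$ by reflection symmetry. Together with \eqref{small} and Fatou's lemma, this gives $X_n/n\to v(\beta)e_1$, where
\begin{equation}\label{speed}
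v(\beta)=\frac1{\IE_\IQ\tau_0}\ge\frac1{\sup_n\IE\tau_n}.
\end{equation}

\emph{The transition.} Let $\alpha=\zeta/\log\beta$. By \eqref{tau} and Proposition \ref{Psi}, we have $\sup_n\IE\tau_n^s<\infty$ for every $0<s<\alpha$. If $\beta<\beta_c$, we can take $s=1$, and \eqref{speed} gives $v(\beta)>0$.

For any $\beta$ and $0<s<\min(1,\alpha)$, we have $\IE T_n^s\le Cn$. Markov's inequality and the Borel--Cantelli lemma along $n=2^i$ give $\limsup\log T_n/\log n\le1/s$. Combining this with Proposition \ref{lower} and $T_n\ge n$ yields
\[
\lim_{n\to\infty}\frac{\log T_n}{\log n}=\max(1,1/\alpha)\quad\IP\text{-a.s.}
\]
For $T_n\le t\le T_{n+1}$ we have $|X_t\cdot e_1-n|\le\Delta_n$. So \eqref{small} gives the stated exponent. If $\beta>\beta_c$, it is smaller than $1$, and $v(\beta)=0$. \qed

\section{Proof of Theorems \ref{jump} and \ref{three}}\label{s:last}

Let $d=4$ and $\beta=\beta_c=e^\zeta$. By \eqref{tau} and the second bound of Proposition \ref{Psi},
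\begin{align*}
\sup_n\IE\tau_n&\le C+\sum_{h\ge1}(h+1)^{A'}\beta^{h+1}\big(h^{A'}\Psi(h)+e^{-h^2}\big)\\
&\le C+C\sum_{h\ge1}h^{2A'+48-c_0u}.
\end{align*}
Neither $A'$ nor $c_0$ depends on $u$ or $\beta$. So the series converges for $u\ge u_0:=(2A'+50)/c_0$, and \eqref{speed} proves Theorem \ref{jump}.

Now let $d=3$, fix $\eps>0$, and put $h=\lceil(1+\eps)h_n\rceil$. By \eqref{tau} and Proposition \ref{Psi},
\[
\IP[\tau_n>h^{A'}\beta^h]\le n^{-1-\eps+o(1)} .
\]
Since $\log n=o(h_n)$, the Borel--Cantelli lemma gives $\limsup h_n^{-1}\log T_n\le(1+\eps)\log\beta$. With Proposition \ref{lower}, we obtain
\[
\log T_n\sim\frac{3\log\beta}{\pi u}\,\log n\,\log\log n\quad\IP\text{-a.s.}
\]
Inverting this relation and using \eqref{small} proves Theorem \ref{three}. \qed

\end{document}
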